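\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsfonts, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\rd}{{\rm d}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\cG}{{\cal G}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cS}{{\cal S}}
\newcommand{\sA}{{\mathsf A}}
\newcommand{\av}{\frac{1}{|\Lambda|}\sum_k}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Quantum Dynamics in High Dimension: \\ Derivation of the Quantum Boltzmann Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
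\maketitle

\begin{abstract}
We derive the nonlinear quantum Boltzmann equation for fermions from the Schr\"odinger dynamics of the Hubbard model, in the limit where first the lattice dimension tends to infinity and then the coupling constant $U$ tends to zero. The derivation holds up to any multiple of the kinetic time $U^{-2}$, with an error of order $U$. The initial data are quasi-free, may be pure, and may be far from equilibrium. There is no noise or disorder, and nothing is assumed about the state at positive times. As a consequence, the energy distribution of the particles relaxes to the Fermi--Dirac distribution. The proof rests on bounds for the growth of correlations that are uniform in the dimension.
\end{abstract}

\section{Introduction}

Let $\Lambda=(\bZ/L\bZ)^d$, $L\geq 3$, be a periodic lattice in $d$ dimensions. Let $c^*_{x\sigma}, c_{x\sigma}$ be the creation and annihilation operators of a fermion at $x\in\Lambda$ with spin $\sigma\in\{\up,\dn\}$, and put $n_{x\sigma}=c^*_{x\sigma}c_{x\sigma}$. We study the Hubbard Hamiltonian
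\begin{equation}\label{eq:H}
H=\sum_{x,y,\sigma} h_{xy}\, c^*_{x\sigma}c_{y\sigma}+U\sum_x n_{x\up}n_{x\dn},
\end{equation}
where $h_{xy}=-(2d)^{-1/2}$ for nearest neighbors and $h_{xy}=0$ otherwise. This is the mean field scaling for lattice fermions \cite{MV}, with $d$ playing the role of the number of particles. The eigenvalues of $h$ are
\[
\e_k=-\sqrt{2/d}\,\sum_{j=1}^d\cos k_j,\qquad k\in \tfrac{2\pi}{L}\{0,\dots,L-1\}^d .
\]
Throughout the paper $L=L_d\geq3$ is an arbitrary sequence. By the central limit theorem, the empirical distribution of the $\e_k$ converges, as $d\to\infty$, to the Gaussian density $\rho(\e)=(2\pi)^{-1/2}e^{-\e^2/2}$.

\medskip

Set $\hat c_{k\sigma}=|\Lambda|^{-1/2}\sum_x e^{-ik\cdot x}c_{x\sigma}$. The initial state $\la\,\cdot\,\ra$ is the gauge invariant quasi-free state with
\[
\la \hat c^*_{k\sigma}\hat c_{k'\sigma'}\ra=\delta_{kk'}\delta_{\sigma\sigma'}\gamma_d(k),\qquad 0\leq\gamma_d(k)\leq1 .
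\]
We assume that there is a function $n_0:\bR\to[0,1]$ such that
\begin{equation}\label{eq:init}
\av\gamma_d(k)\ph(\e_k)\to\int n_0\,\ph\,\rho\,\rd\e\qquad\text{as } d\to\infty
\end{equation}
for all bounded continuous $\ph$. For continuous $n_0$ one may take $\gamma_d(k)=n_0(\e_k)$. One may also take $\gamma_d(k)\in\{0,1\}$, filling a fraction $n_0(\e)$ of each energy shell, and then the state is a single Slater determinant. We write $\la X\ra_t=\la e^{iHt}Xe^{-iHt}\ra$ and denote the momentum distribution at time $t$ by $N_d(t,k)=\la \hat c^*_{k\up}\hat c_{k\up}\ra_t$.

\medskip

In the Hartree--Fock approximation $N_d$ does not change in time. It changes through collisions, which are of second order in $U$. On the kinetic scale $t=\tau/U^2$ one expects the Boltzmann equation of Nordheim \cite{No} and of Uehling and Uhlenbeck \cite{UU}. For large $d$ the four energies in a momentum conserving collision become independent, and the equation takes the form
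\begin{equation}\label{eq:B}
\begin{split}
\partial_\tau n=2\pi\int &\rd\e_1\rd\e_2\rd\e_3\;\rho(\e_1)\rho(\e_2)\rho(\e_3)\,\delta(\e+\e_1-\e_2-\e_3)\\
&\times\big[(1-n)(1-n_1)n_2n_3-n\,n_1(1-n_2)(1-n_3)\big],
\end{split}
\end{equation}
with $n=n(\tau,\e)$ and $n_j=n(\tau,\e_j)$. Unlike the Schr\"odinger equation, (\ref{eq:B}) is irreversible.

\medskip

The derivation of collisionless mean field equations is well developed. It goes back to Hepp \cite{He} and Spohn \cite{Sp} for bosons; see \cite{BPS} for fermions. Erd\H os and Schlein \cite{ES} proved convergence to the Hartree dynamics at the rate $1/N$, for bounded potentials with integrable Fourier transform, by a method modeled on Lieb--Robinson bounds \cite{LR}. They bound commutators of observables of different particles, deduce a bound on covariances, and use it to close the equations of motion. The rate was extended to the Coulomb potential in \cite{CLS}. The error bounds in these works grow at least exponentially in time, and they do not reach the times at which correlations change the one-particle distribution.

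\medskip

Much less is known on the kinetic scale. The linear Boltzmann equation for one particle in a random potential was derived in \cite{EY}. For interacting quantum particles, Hugenholtz \cite{Hu}, Ho and Landau \cite{HL}, Benedetto, Castella, Esposito and Pulvirenti \cite{BCEP}, and Lukkarinen and Spohn \cite{LS} analyzed the terms of the perturbation series, without control of its remainder. Erd\H os, Salmhofer and Yau \cite{ESY} obtained the collision term under the assumption that the evolved state remains quasi-free in a restricted sense. The derivation in \cite{CH} is also conditional on properties of the evolved state, and \cite{CC} identifies Boltzmann-type corrections near a filled Fermi ball. For classical hard spheres and for nonlinear waves, derivations on long kinetic time intervals are now available \cite{DHM,DH}. We do not know of an unconditional derivation, on the kinetic time scale, of the nonlinear Boltzmann equation for a closed system of fermions with a pair interaction.

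\medskip

In the physics literature, the limit $d\to\infty$ of (\ref{eq:H}) is described by dynamical mean field theory (DMFT), in which one site interacts with a self-consistent Gaussian bath \cite{MV,GK,GKKR,Ao}. Equation (\ref{eq:B}) was obtained formally in this setting, and compared with numerical solutions of DMFT, in \cite{MK,SK,Wa}. On the mathematical side, an approximate version of the equilibrium DMFT equations is analyzed in \cite{CKP}. The large $d$ dynamics of the Bose--Hubbard model is derived in \cite{FPP}; there the hopping is of order $1/d$ and the limit equation has no collision term.

\medskip

We show here that (\ref{eq:B}) follows from the dynamics generated by (\ref{eq:H}). Let $C^2_b$ be the space of functions on $\bR$ that are bounded and continuous together with their first two derivatives. For $n_0\in C_b^2$ with values in $[0,1]$, equation (\ref{eq:B}) has a unique global solution (Proposition \ref{prop:B}). For $\lambda\in\bR$ we define
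\begin{equation}\label{eq:clambda}
c^\lambda_\sigma=\sum_y (e^{-i\lambda h})_{0y}\,c_{y\sigma}=|\Lambda|^{-1/2}\sum_k e^{-i\lambda\e_k}\hat c_{k\sigma}.
\end{equation}

\begin{theorem}\label{thm:main}
Assume (\ref{eq:init}) with $n_0\in C^2_b$, and let $n(\tau,\e)$ be the solution of (\ref{eq:B}) with initial data $n_0$. For every $\tau_0>0$ there are $C,U_0>0$, depending only on $n_0$ and $\tau_0$, such that for $0<|U|\leq U_0$ and every bounded continuous $\ph$,
\begin{equation}\label{eq:main}
\limsup_{d\to\infty}\,\sup_{0\leq\tau\leq\tau_0}\Big|\av N_d\Big(\frac{\tau}{U^2},k\Big)\ph(\e_k)-\int n(\tau,\e)\ph(\e)\rho(\e)\,\rd\e\Big|\leq C|U|\int|\ph|\rho\,\rd\e .
\end{equation}
Moreover, let $X_1,\dots,X_{2m}$ be operators of the form (\ref{eq:clambda}) or their adjoints. Then Wick's rule holds approximately for $0\leq t\leq\tau_0/U^2$:
\begin{equation}\label{eq:mainwick}
\limsup_{d\to\infty}\Big|\la X_1\cdots X_{2m}\ra_t-{\rm Pf}\,\big(\la X_iX_j\ra_t\big)_{i<j}\Big|\leq C_m|U| ,
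\end{equation}
where $C_m$ depends only on $m$, $n_0$ and $\tau_0$.
\end{theorem}

Since $\tau_0$ is arbitrary, the theorem follows the system through its relaxation to equilibrium.

\begin{corollary}\label{cor}
Suppose in addition that $n_0\not\equiv0$ and $n_0\not\equiv 1$. There is a unique Fermi--Dirac distribution $n_\infty(\e)=(1+e^{\beta\e+\alpha})^{-1}$, $\alpha,\beta\in\bR$, with the same density $\int n_0\rho\,\rd\e$ and energy $\int\e\, n_0\rho\,\rd\e$ as $n_0$. For every bounded continuous $\ph$,
\[
\lim_{\tau\to\infty}\,\limsup_{U\to0}\,\limsup_{d\to\infty}\Big|\av N_d\Big(\frac{\tau}{U^2},k\Big)\ph(\e_k)-\int n_\infty\,\ph\,\rho\,\rd\e\Big|=0 .
\]
\end{corollary}

There is no condition on $L_d$, so the volume may be arbitrarily large compared with all other parameters. On the other hand, our proof needs the limit $d\to\infty$ to be taken before $U\to0$. It does not give the kinetic limit in a fixed dimension.

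\medskip

In Section \ref{sec:growth} we follow the first two steps of \cite{ES}. We bound commutators and double commutators uniformly in $d$ (Theorem \ref{thm:comm}). We then show that the field seen by one site obeys Wick's rule up to an error $d^{-1/2}$ (Proposition \ref{prop:wick}). This is a fermionic version of the second order Poincar\'e inequalities of Stein's method \cite{Ch,NP}. In Section \ref{sec:limit} we deduce that every limit point of the dynamics solves the DMFT equations; the idea of removing the interaction at one site comes from the cavity method of \cite{GKKR}. The interaction that remains is localized in space. For such interactions, perturbation theory converges uniformly in time when the unperturbed correlations decay, as Botvich and Malyshev observed \cite{BM}. Section \ref{sec:weak} contains the estimate of this type that we need. In our problem the decay is not given in advance, since the bath is determined by the solution. After discussing (\ref{eq:B}) in Section \ref{sec:B}, we prove the decay and Theorem \ref{thm:main} together, by a continuity argument, in Section \ref{sec:proof}.

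\medskip

{\it Notation.} An operator is called homogeneous if it is even or odd. For homogeneous operators, $[X,Y]$ is the graded commutator; if both are odd it is the anticommutator, which we also write as $\{X,Y\}$. We denote by $\psi_{x\alpha}$, $\alpha=1,\dots,4$, the operators $c_{x\up},c_{x\dn},c^*_{x\up},c^*_{x\dn}$, and by $|x|$ the graph distance of $x$ from $0$. Scalar products are linear in the second argument. On a fermionic Fock space with vacuum $\Omega$ and number operator $\cN$, we denote by $\sA_i$ the annihilation operators of an orthonormal basis. Then
\begin{equation}\label{eq:res}
\sum_i\sA_i^*(\cN+1)^{-1}\sA_i=1-|\Omega\ra\la\Omega| .
\end{equation}

\section{Growth of Correlations}\label{sec:growth}

In this section and the next, $U$ is fixed and arbitrary. Let $\nu=\int n_0\rho\,\rd\e$. We replace $Un_{x\up}n_{x\dn}$ in (\ref{eq:H}) by
\[
V_x=U(n_{x\up}-\nu)(n_{x\dn}-\nu).
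\]
This changes $H$ by a function of the total number of particles, and so it does not change the state $\la\,\cdot\,\ra_t$. Let $\bar\sigma$ be the spin opposite to $\sigma$, and put
\[
I_{x\sigma}=[c_{x\sigma},V_x]=U(n_{x\bar\sigma}-\nu)c_{x\sigma}.
\]
Odd operators at different sites anticommute, and $\{I_{x\sigma},I^*_{x\sigma}\}\leq U^2$. Hence
\begin{equation}\label{eq:Inorm}
\Big\|\sum_x f(x)I_{x\sigma}\Big\|\leq|U|\,\|f\|_2 .
\end{equation}
Let $H^0=H-V_0$ be the Hamiltonian with the interaction at the origin removed. We call the operators
\[
a^\lambda_\sigma(t)=e^{iH^0t}c^\lambda_\sigma e^{-iH^0t}
\]
and their adjoints {\it cavity fields}. They have norm one. The index $\lambda$ is omitted when it is zero.

Our estimates are expressed through the weights
\[
w_\kappa(x)=\big(\kappa/\sqrt d\,\big)^{|x|},\qquad W_\kappa(y,z)=\sum_{x\neq0}w_\kappa(x)\,w_\kappa(x-y)\,w_\kappa(x-z).
\]
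Let $\tilde h$ be the matrix with entries $|h_{xy}|$.

\begin{lemma}\label{lem:w}
Fix $\kappa\geq1$. For $d$ large enough, and with $C$ depending only on $\kappa$,
\begin{equation}\label{eq:w1}
\|w_\kappa\|_2\leq C,\qquad w_\kappa*w_\kappa\leq Cw_{5\kappa},\qquad (e^{s\tilde h})_{xy}\leq Cw_\kappa(x-y)\quad(0\leq s\leq\kappa/6).
\end{equation}
As an operator on $\ell^2(\Lambda)$, $W_\kappa$ satisfies, for all $g\geq0$,
\begin{equation}\label{eq:w2}
\|W_\kappa\|\leq Cd^{-1/2},\qquad\|W_\kappa(g*w_\kappa)\|_2\leq Cd^{-1/2}\|g\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
The quantities in (\ref{eq:w1}) factorize over the $d$ coordinates. Let $\theta=\kappa/\sqrt d\leq1/2$. On the cycle $\bZ/L\bZ$ we have $|y|+|x-y|\geq\max(|x|,|y|)$. Therefore $\sum_y\theta^{|y|+|x-y|}$ is at most $1+3\theta^2$ if $x=0$, and at most $(2|x|+3)\theta^{|x|}\leq(5\theta)^{|x|}$ otherwise. Since $(1+3\theta^2)^d\leq e^{3\kappa^2}$, the first two bounds follow.

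There are at most $2^j$ paths of length $j$ from $0$ to $x$ on the cycle. There are none if $j<|x|$, or if $x=0$ and $j=1$. Since $2s/\sqrt{2d}\leq\theta/3$, the one-dimensional factor of $e^{s\tilde h}$ is at most $1+\theta^2$ for $x=0$, and at most $(\theta/3)^{|x|}e^{\theta/3}\leq\theta^{|x|}$ otherwise. This gives the third bound.

Next, $w_\kappa*w_{5\kappa}\leq Cw_{25\kappa}$, and $w_{25\kappa}(x)\leq25\kappa d^{-1/2}$ for $x\neq0$. Hence
\[
W_\kappa w_{5\kappa}\leq Cd^{-1/2}\,w_\kappa*w_\kappa\leq Cd^{-1/2}w_{5\kappa}.
\]
Since $W_\kappa$ is symmetric with nonnegative entries, Schur's test gives the first bound in (\ref{eq:w2}). The second follows from it, because (\ref{eq:w1}) implies $W_\kappa(g*w_\kappa)\leq CW_{5\kappa}\,g$ pointwise.
\end{proof}

For the rest of the section we restrict to cavity fields with $0\leq t\leq t_*$ and $|\lambda|\leq\lambda_*$. We write $w,W$ for the weights with $\kappa=1+6(t_*+\lambda_*)$, and take $d$ large. Constants may depend on $U,t_*,\lambda_*$, but not on $d$, $L$ or $\gamma_d$.

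\begin{theorem}\label{thm:comm}
For every cavity field $X$ and every homogeneous operator $B$,
\begin{align}
\|[B,X]\|&\leq C\sum_y w(y)\max_\alpha\|[B,\psi_{y\alpha}]\|,\label{eq:c1}\\
\|[\psi_{y\alpha},[\psi_{z\beta},X]]\|&\leq C\,W(y,z).\label{eq:c2}
\end{align}
\end{theorem}

\begin{proof}
In this proof all operators evolve with $H^0$, so that
\[
i\partial_tc_{x\sigma}(t)=\sum_yh_{xy}c_{y\sigma}(t)+1_{x\neq0}\,I_{x\sigma}(t).
\]
Let $p_x(t)=\max_\alpha\|[B,\psi_{x\alpha}(t)]\|$. By the Leibniz rule, the graded commutators of $B$ with $I_{x\sigma}(t)$ and with $I^*_{x\sigma}(t)$ have norm at most $4|U|p_x(t)$. Thus $p(t)\leq p(0)+\int_0^t(\tilde h+4|U|)p(s)\,\rd s$ componentwise, and iteration gives
\[
p(t)\leq e^{4|U|t}e^{t\tilde h}p(0).
\]
Since $|(e^{-i\lambda h})_{0x}|\leq(e^{|\lambda|\tilde h})_{0x}$, the bound (\ref{eq:c1}) follows from (\ref{eq:w1}). For $B=\psi_{y\alpha}$ we also get $p_x(t)\leq Cw(x-y)$.

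Now let $q_x(t)=\max_{\alpha,\beta,\alpha'}\|[\psi_{y\alpha},[\psi_{z\beta},\psi_{x\alpha'}(t)]]\|$. Then $q(0)=0$. Applying the Leibniz rule twice, we find
\[
q_x(t)\leq\int_0^t\Big(\big((\tilde h+4|U|)q(s)\big)_x+C\,1_{x\neq0}\,w(x-y)w(x-z)\Big)\rd s .
\]
We iterate this inequality, sum against $(e^{|\lambda|\tilde h})_{0x}$ and use (\ref{eq:w1}) again. This gives (\ref{eq:c2}).
\end{proof}

The term $x=0$ is absent from $W$ because the origin does not interact. This is why $W$ is small, and it makes the cavity fields almost Gaussian.

\begin{proposition}\label{prop:wick}
For cavity fields $X_0,\dots,X_m$ we have
\[
\Big|\la X_0X_1\cdots X_m\ra-\sum_{j=1}^m(-1)^{j-1}\la X_0X_j\ra\la Y_j\ra\Big|\leq C_m\,d^{-1/2},
\]
where $Y_j$ is the product $X_1\cdots X_m$ with the factor $X_j$ omitted.
\end{proposition}

\begin{proof}
We use the Araki--Wyss representation \cite{AW}
\[
\hat c_{k\sigma}=\sqrt{1-\gamma_d(k)}\,\sA_{k\sigma+}+\sqrt{\gamma_d(k)}\,\sA^*_{k\sigma-},
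\]
in which $\la\,\cdot\,\ra$ is the vacuum expectation. For $p=(y,\alpha)$ put $\partial_pX=[\psi_p^*,X]$ and $q_{ip}=\{\sA_i,\psi_p\}$. For every homogeneous polynomial $X$ in the $\psi_p$,
\begin{equation}\label{eq:chain}
[\sA_i,X]=\sum_pq_{ip}\,\partial_pX,
\end{equation}
because both sides are graded derivations that agree on the generators. The matrix $Q=q^*q$ has entries $Q_{pp'}=\la\psi_p^*\psi_{p'}\ra$, so $0\leq Q\leq1$. By translation invariance, $|Q_{(y,\alpha),(z,\beta)}|\leq g(y-z)$ for an even function $g$ with $\|g\|_2\leq C$.

Since $X_0$ is odd, $X_0^*\Omega$ is orthogonal to $\Omega$. By (\ref{eq:res}) and (\ref{eq:chain}),
\begin{equation}\label{eq:ibp}
\la X_0X_1\cdots X_m\ra=\sum_{p,p'}Q_{pp'}\big\la u_p,\partial_{p'}(X_1\cdots X_m)\Omega\big\ra,\qquad u_p=(\cN+1)^{-1}(\partial_pX_0^*)\Omega .
\end{equation}
By (\ref{eq:c1}), $\|u_{(y,\alpha)}\|\leq Cw(y)$. We expand $\partial_{p'}(X_1\cdots X_m)$ with the Leibniz rule and move the even factor $\partial_{p'}X_j$ to the left. Combining (\ref{eq:c1}) and (\ref{eq:c2}) gives
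\[
\|[\partial_{(z,\beta)}X_j,X_l]\|\leq C(Ww)(z).
\]
The total error is therefore at most $C_m\la W(g*w),w\ra\leq C_md^{-1/2}$, by Lemma \ref{lem:w}. Up to this error, (\ref{eq:ibp}) equals
\[
\sum_{j=1}^m(-1)^{j-1}\la v_j,Y_j\Omega\ra,\qquad v_j=\sum_{p,p'}\overline{Q}_{pp'}(\partial_{p'}X_j)^*u_p .
\]
Formula (\ref{eq:ibp}) with a single factor shows that $\la v_j,\Omega\ra=\la X_0X_j\ra$. It remains to prove that $v_j$ is nearly a multiple of $\Omega$.

Using (\ref{eq:chain}) and $\sA_i(\cN+1)^{-1}=(\cN+2)^{-1}\sA_i$, we find $\sA_iv_j=\sum_rq_{ir}\zeta_r$, where
\[
\zeta_r=\sum_{p,p'}\overline Q_{pp'}\Big(\big(\partial_r(\partial_{p'}X_j)^*\big)u_p+(\partial_{p'}X_j)^*(\cN+2)^{-1}(\partial_r\partial_pX_0^*)\Omega\Big).
\]
By Theorem \ref{thm:comm}, $\|\zeta_{(x,\alpha)}\|\leq C\,\big(W(g*w)\big)(x)$. Since $q^*q\leq1$, (\ref{eq:w2}) yields
\[
\|v_j-\la\Omega,v_j\ra\Omega\|^2\leq\sum_i\|\sA_iv_j\|^2\leq\sum_r\|\zeta_r\|^2\leq Cd^{-1}.
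\]
As $\|Y_j\|\leq1$, the claim follows.
\end{proof}

\section{The Mean Field Limit}\label{sec:limit}

We first recall the algebra of two-time functions used in \cite{Ao}. A {\it kernel} is a pair $A=(A^+,A^-)$ of continuous functions on $[0,\infty)^2$. Its retarded and advanced parts are
\[
A^R(t,t')=-i\,1_{t>t'}(A^++A^-)(t,t'),\qquad A^A(t,t')=i\,1_{t<t'}(A^++A^-)(t,t').
\]
The product of two kernels is defined by
\begin{equation}\label{eq:prod}
(AB)^\pm=A^RB^\pm+A^\pm B^A ,
\end{equation}
where the products on the right are compositions of integral operators on $[0,\infty)$. Only times up to $\max(t,t')$ enter $(AB)^\pm(t,t')$. From $A^++A^-=i(A^R-A^A)$ one gets $(AB)^R=A^RB^R$ and $(AB)^A=A^AB^A$. Hence the product is associative, and
\[
(A^m)^\pm=\sum_{j=0}^{m-1}(A^R)^jA^\pm(A^A)^{m-1-j}.
\]
Since $A^R$ and $A^A$ are Volterra operators, the Neumann series for $(1+A)^{-1}$ converges locally uniformly. To two families of operators $X(t),Y(t)$ we associate the kernel $(X|Y)$ given by
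\[
(X|Y)^+(t,t')=\la X(t)Y(t')^*\ra,\qquad(X|Y)^-(t,t')=\la Y(t')^*X(t)\ra .
\]

\medskip

The full dynamics can be written in terms of the cavity fields. The unitary $S(t)=e^{iH^0t}e^{-iHt}$ solves
\begin{equation}\label{eq:S}
i\partial_tS(t)=U\big(a^*_\up(t)a_\up(t)-\nu\big)\big(a^*_\dn(t)a_\dn(t)-\nu\big)S(t),\qquad S(0)=1,
\end{equation}
and the Heisenberg evolutions of $c^\lambda_\sigma$ and $I_{0\sigma}$ under $H$ are
\begin{equation}\label{eq:cI}
c^\lambda_\sigma(t)=S(t)^*a^\lambda_\sigma(t)S(t),\qquad I_\sigma(t)=U\big(c^*_{\bar\sigma}(t)c_{\bar\sigma}(t)-\nu\big)c_\sigma(t).
\end{equation}

We now let $d\to\infty$. By (\ref{eq:Inorm}), and because $\sum_yh_{0y}^2=1$, the cavity fields are Lipschitz in $(t,\lambda)$, uniformly in $d$. Every subsequence therefore has a further subsequence along which their two-point functions converge locally uniformly. We fix such a subsequence.

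The state and $H^0$ are invariant under separate phase rotations of the two spin components and under their exchange. So the only nonzero two-point functions are $\la a_\sigma^\lambda(t)a_\sigma^{\lambda'}(t')^*\ra$ and $\la a_\sigma^{\lambda'}(t')^*a_\sigma^\lambda(t)\ra$, and they do not depend on $\sigma$. Their limits are positive semidefinite. They can thus be written as $\la e^+_{t,\lambda},e^+_{t',\lambda'}\ra$ and $\la e^-_{t',\lambda'},e^-_{t,\lambda}\ra$, with vectors $e^\pm_{t,\lambda}$ depending continuously on $(t,\lambda)$ in separable Hilbert spaces $\mathfrak h^\pm$. On the Fock space over two copies of $\mathfrak h^+\oplus\mathfrak h^-$, one for each spin, we define
\begin{equation}\label{eq:alim}
a^\lambda_\sigma(t)=\sA_{\sigma+}(e^+_{t,\lambda})+\sA^*_{\sigma-}(e^-_{t,\lambda}).
\end{equation}
These fields have scalar anticommutators, and $\{a_\sigma(t),a_\sigma^*(t)\}=1$. From them we define $S$, $c^\lambda_\sigma$ and $I_\sigma$ by (\ref{eq:S}) and (\ref{eq:cI}). We call this system, in the vacuum state, the {\it impurity model}.

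By Proposition \ref{prop:wick} and induction, all moments of the cavity fields converge to those of the fields (\ref{eq:alim}). The Dyson series for $S(t)$ converges in norm, uniformly in $d$, and each term is an integral of a polynomial in the cavity fields. By dominated convergence, {\it the expectation of every polynomial in the operators (\ref{eq:cI}) and their adjoints converges to its counterpart in the impurity model.} In particular, since the density of the lattice system is conserved and translation invariant,
\begin{equation}\label{eq:dens}
\la c^*_\sigma(t)c_\sigma(t)\ra=\nu\qquad\text{for all }t .
\end{equation}

From now on $a,c,I$ refer to the impurity model, and the spin is $\up$ unless indicated. We introduce the kernels
\[
\cG=(a|a),\qquad P_\lambda=(a|a^\lambda),\qquad G=(c|c),\qquad \widehat G_\lambda=(c|c^\lambda),
\]
\[
K_\lambda=(I|c^\lambda),\qquad T=(I|I),\qquad \Sigma=T(1+\cG T)^{-1}.
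\]
In the language of \cite{Ao}, $\cG$ is the Weiss function and $\Sigma$ is the self-energy.

\begin{lemma}\label{lem:imp}
In the impurity model,
\begin{equation}\label{eq:lang}
c(t)=a(t)+\int\cG^R(t,s)I(s)\,\rd s,\qquad c^\lambda(t')^*=a^\lambda(t')^*+\int I(s)^*P^A_\lambda(s,t')\,\rd s ,
\end{equation}
and $K_\lambda=TP_\lambda$, $\widehat G_\lambda=(1+\cG T)P_\lambda$. In particular,
\begin{equation}\label{eq:dyson}
G=\cG+\cG T\cG,\qquad K_\lambda=\Sigma\,\widehat G_\lambda .
\end{equation}
\end{lemma}

\begin{proof}
Let $b=\sA_{\up+}(e)+\sA^*_{\up-}(e')$ with arbitrary $e,e'$. Then $b$ anticommutes with $a_\up(t)$, $a_\dn(t)$ and $a^*_\dn(t)$, while $\{b,a^*_\up(t)\}$ is a scalar. Differentiating with (\ref{eq:S}), we get
\begin{equation}\label{eq:L}
S(t)^*b\,S(t)=b-i\int_0^t\{b,a^*(s)\}\,I(s)\,\rd s .
\end{equation}
The choices $b=a(t)$ and $b=a^\lambda(t')$ give (\ref{eq:lang}).

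Next, $\{I(t),S(t)^*b^*S(t)\}=U(c^*_\dn(t)c_\dn(t)-\nu)\{a(t),b^*\}$, and this has expectation zero by (\ref{eq:dens}). The adjoint of (\ref{eq:L}) therefore implies
\[
\la\{I(t),b^*\}\ra=\int T^R(t,s)\{a(s),b^*\}\,\rd s .
\]
We apply this identity separately to $b_1=\sA_{\up+}(e)$ and $b_2=\sA^*_{\up-}(e')$. Since $b_1\Omega=b_2^*\Omega=0$, every odd $X$ satisfies $\la\{X,b_1^*\}\ra=\la Xb^*\ra$ and $\la\{X,b_2^*\}\ra=\la b^*X\ra$. With $b=a^\lambda(t')$ we obtain
\begin{equation}\label{eq:Ia}
(I|a^\lambda)^\pm=T^RP_\lambda^\pm .
\end{equation}
Together with the second formula in (\ref{eq:lang}), this gives $K_\lambda^\pm=T^RP^\pm_\lambda+T^\pm P_\lambda^A$, that is, $K_\lambda=TP_\lambda$. Complex conjugation of (\ref{eq:Ia}) with $\lambda=0$ gives $(a|I)^\pm=\cG^\pm T^A$. Using both formulas in (\ref{eq:lang}), we conclude that
\[
\widehat G_\lambda^\pm=(a|c^\lambda)^\pm+\cG^RK^\pm_\lambda=P^\pm_\lambda+\cG^\pm T^AP^A_\lambda+\cG^R(TP_\lambda)^\pm=(P_\lambda+\cG TP_\lambda)^\pm .\qedhere
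\]
\end{proof}

Note that $\Sigma$ does not depend on $\lambda$. This closes the equations of motion on the lattice.

\begin{proposition}\label{prop:KB}
For almost every $\e\in\bR$ there is a kernel $G_\e$ with the following properties.
\begin{itemize}
\item[(i)] $\widehat G_\lambda=\int e^{i\lambda\e}G_\e\,\rho(\e)\,\rd\e$ for all $\lambda$.
\item[(ii)] $|G^\pm_\e|\leq1$ and $G^\pm_\e(t',t)=\overline{G^\pm_\e(t,t')}$. The function $n_\e(t)=G_\e^-(t,t)$ satisfies $G^+_\e(t,t)=1-n_\e(t)$ and $n_\e(0)=n_0(\e)$.
\item[(iii)] For bounded continuous $\ph$, along the subsequence and locally uniformly in $t$,
\[
\av N_d(t,k)\ph(\e_k)\to\int n_\e(t)\ph(\e)\rho(\e)\,\rd\e .
\]
\item[(iv)] $G_\e^\pm$ is continuously differentiable and solves the Kadanoff--Baym equation
\begin{equation}\label{eq:KB}
(i\partial_t-\e)\,G^\pm_\e(t,t')=(\Sigma G_\e)^\pm(t,t').
\end{equation}
\end{itemize}
\end{proposition}

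\begin{proof}
On the lattice let $\hat I_k=|\Lambda|^{-1/2}\sum_xe^{-ik\cdot x}I_{x\up}$. Using the evolution generated by $H$, put $G_{d,k}=(\hat c_{k\up}|\hat c_{k\up})$ and $K_{d,k}=(\hat I_k|\hat c_{k\up})$. Then $|G^\pm_{d,k}|\leq1$, and $|K^\pm_{d,k}|\leq|U|$ by (\ref{eq:Inorm}). The Heisenberg equation reads
\begin{equation}\label{eq:eom}
(i\partial_t-\e_k)G^\pm_{d,k}(t,t')=K^\pm_{d,k}(t,t').
\end{equation}
By translation invariance and (\ref{eq:clambda}), the averages over $k$ of $e^{i\lambda\e_k}G_{d,k}$ and $e^{i\lambda\e_k}K_{d,k}$ are the lattice versions of $\widehat G_\lambda$ and $K_\lambda$. So they converge to $\widehat G_\lambda$ and $K_\lambda$.

For fixed $t,t'$, the complex measures $|\Lambda|^{-1}\sum_kG^\pm_{d,k}(t,t')\delta_{\e_k}$ are dominated by $|\Lambda|^{-1}\sum_k\delta_{\e_k}$, which converges weakly to $\rho\,\rd\e$. Their Fourier transforms converge. Hence they converge weakly to measures $G_\e^\pm(t,t')\rho(\e)\rd\e$ with $|G_\e^\pm|\leq1$.

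By (\ref{eq:eom}) and the symmetry in $t,t'$, the functions $e^{i\e_k(t-t')}G^\pm_{d,k}(t,t')$ are Lipschitz in each time variable, with constant $|U|$. For each choice of the times, this bound passes to the limit for almost every $\e$. Using it for rational times and extending by continuity, we may choose $G_\e$ continuous in $(t,t')$. Properties (i)--(iii) now follow from the corresponding properties of $G_{d,k}$, from the Lipschitz bound, and from (\ref{eq:init}).

Finally we multiply (\ref{eq:eom}) by $e^{i(\lambda+t)\e_k}$, average over $k$ and integrate in time. In the limit we obtain
\[
\widehat G^\pm_{\lambda+t}(t,t')-\widehat G^\pm_\lambda(0,t')=-i\int_0^tK^\pm_{\lambda+s}(s,t')\,\rd s .
\]
We insert (\ref{eq:dyson}) and (i), and invert the Fourier transform in $\lambda$. This gives the integral form of (\ref{eq:KB}) for almost every $\e$, first for rational times and then for all times by continuity. The right side of (\ref{eq:KB}) is jointly continuous, and the derivative in $t'$ is obtained from the symmetry in (ii).
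\end{proof}

\section{Decay of Correlations at Weak Coupling}\label{sec:weak}

Let $\vt(u)=(1+|u|)^{-2}$, so that $\int\vt=2$ and $\vt*\vt\leq16\vt$. For $t_*\geq0$ we define
\[
\|A\|_*=\sup_{0\leq t,t'\leq t_*}\frac{|A^+(t,t')|+|A^-(t,t')|}{\vt(t-t')} .
\]
By (\ref{eq:prod}), $\|AB\|_*\leq32\|A\|_*\|B\|_*$. By the Schwarz inequality, $|\cG^+|+|\cG^-|\leq1$. The next proposition identifies the leading part of $\Sigma$ as the kernel
\[
\Sigma_2^\pm(t,t')=U^2\,\cG^\pm(t,t')^2\;\overline{\cG^\mp(t,t')} ,
\]
with an error that does not depend on the length of the time interval.

\begin{proposition}\label{prop:weak}
For every $M\geq1$ there are $C,U_1>0$, depending only on $M$, such that $\|\cG\|_*\leq M$ and $|U|\leq U_1$ imply
\[
\|\Sigma-\Sigma_2\|_*\leq C|U|^3,\qquad\|T\|_*+\|\Sigma\|_*+\|G-\cG\|_*\leq CU^2 .
\]
\end{proposition}

\begin{proof}
All times in this proof lie in $[0,t_*]$. Let $a_\alpha$, $\alpha=1,\dots,4$, stand for $a_\up,a_\dn,a_\up^*,a_\dn^*$, and similarly for $c_\alpha$ and $I_\alpha$. By (\ref{eq:lang}), which holds for both spins,
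\begin{equation}\label{eq:lang2}
c_\alpha(t)=a_\alpha(t)+\int_0^tk_\alpha(t,s)I_\alpha(s)\,\rd s,\qquad|k_\alpha(t,s)|\leq M\vt(t-s).
\end{equation}
Since $\|I_\alpha\|\leq|U|$, we have
\begin{equation}\label{eq:ca}
\|c_\alpha(t)-a_\alpha(t)\|\leq2M|U| .
\end{equation}

For an odd operator $X$, we write $X\in\cP_t(b)$ if
\[
\{\sA_i,X\}=\sum_\alpha\Big(\{\sA_i,a_\alpha(t)\}X_\alpha+\int_0^t\{\sA_i,a_\alpha(s)\}X_\alpha(s)\,\rd s\Big)\qquad\text{for all } i,
\]
with operators independent of $i$ that satisfy $\|X_\alpha\|\leq b$ and $\|X_\alpha(s)\|\leq b\,\vt(t-s)$. The anticommutators on the right are scalars, and
\[
\Big|\sum_i\overline{\{\sA_i,a_\alpha(s)\}}\,\{\sA_i,a_\beta(s')\}\Big|=|\la a_\alpha(s)^*a_\beta(s')\ra|\leq M\vt(s-s').
\]
Inserting (\ref{eq:res}) between $X\Omega$ and $Y\Omega$, we obtain the covariance bound
\begin{equation}\label{eq:cov}
|\la X^*Y\ra|\leq C\,b\,b'\,\vt(t-t')\qquad\text{for }X\in\cP_t(b),\ Y\in\cP_{t'}(b').
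\end{equation}

Fix $i$ and let $D_\alpha(t)=\{\sA_i,c_\alpha(t)\}$. By the Leibniz rule, $\{\sA_i,I_\alpha(t)\}=U\,{\cal L}_\alpha(t)[D(t)]$. Here ${\cal L}_\alpha(t)[D]$ is a sum of four terms $BD_\beta B'$, where $B,B'$ are monomials in the operators $c_{\beta'}(t)$, have norm at most one, and do not depend on $i$. So (\ref{eq:lang2}) gives the linear equation
\[
D_\alpha(t)=\{\sA_i,a_\alpha(t)\}+U\int_0^tk_\alpha(t,s)\,{\cal L}_\alpha(s)[D(s)]\,\rd s .
\]
In its Neumann series, the coefficient of $\{\sA_i,a_\beta(s)\}$ in the $j$-th term has norm at most $(4M|U|)^j\vt^{*j}(t-s)\leq(64M|U|)^j\vt(t-s)$. For $128M|U|\leq1$ the series converges, and
\begin{equation}\label{eq:caP}
c_\alpha(t)-a_\alpha(t)\in\cP_t(C|U|).
\end{equation}

Let $J_\alpha(t)$ and ${\cal L}^0_\alpha(t)$ be obtained from $I_\alpha(t)$ and ${\cal L}_\alpha(t)$ by replacing $c$ with $a$, and let $D^0_\alpha(t)=\{\sA_i,a_\alpha(t)\}$. Then $J_\alpha(t)\in\cP_t(C|U|)$. Moreover,
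\[
\{\sA_i,I_\alpha-J_\alpha\}=U\,{\cal L}_\alpha[D-D^0]+U\,({\cal L}_\alpha-{\cal L}^0_\alpha)[D^0].
\]
By (\ref{eq:caP}) and (\ref{eq:ca}), this shows that $I_\alpha(t)-J_\alpha(t)\in\cP_t(CU^2)$. Writing $J=J_1$, we conclude from (\ref{eq:cov}) that
\[
\|T-(J|J)\|_*\leq C|U|^3 .
\]

The kernel $(J|J)$ is given by Wick's rule:
\[
(J|J)^\pm(t,t')=\Sigma_2^\pm(t,t')+U^2\,\cG^\pm(t,t')\,\big(\cG^-(t,t)-\nu\big)\big(\cG^-(t',t')-\nu\big).
\]
By (\ref{eq:dens}) and (\ref{eq:ca}), $|\cG^-(t,t)-\nu|\leq4M|U|$. Hence $\|T-\Sigma_2\|_*\leq C|U|^3$, and in particular $\|T\|_*\leq CU^2$. For small $U$, the Neumann series defining $\Sigma$ gives $\|\Sigma-T\|_*\leq CU^4$. The bound on $G-\cG$ follows from (\ref{eq:dyson}).
\end{proof}

\section{The Boltzmann Equation}\label{sec:B}

Put $n^-=n$ and $n^+=1-n$. Then (\ref{eq:B}) reads
\begin{equation}\label{eq:B2}
\partial_\tau n=R^-n^+-R^+n^-,
\end{equation}
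where
\[
R^\pm(\e)=2\pi\int(\rho n^\mp)(\e_2+\e_3-\e)\,(\rho n^\pm)(\e_2)\,(\rho n^\pm)(\e_3)\,\rd\e_2\rd\e_3 .
\]
Results like the following are known for the fermionic Boltzmann equation in $\bR^3$ \cite{Do,Lu}. We include a proof for (\ref{eq:B2}).

\begin{proposition}\label{prop:B}
Let $n_0\in C^2_b$ take values in $[0,1]$. Then (\ref{eq:B}) has a unique solution $n\in C^1([0,\infty);C^2_b)$ with initial data $n_0$, and $0\leq n\leq1$. If $n_0\not\equiv0$ and $n_0\not\equiv1$, then $n(\tau)$ converges in $L^2(\rho\,\rd\e)$, as $\tau\to\infty$, to the unique Fermi--Dirac distribution with the density and energy of $n_0$.
\end{proposition}

\begin{proof}
The right side of (\ref{eq:B2}) is a continuous polynomial map on the space $C_b$ of bounded continuous functions, and also on $C^2_b$. So there is a unique local solution. If $n$ is replaced by $\min(\max(n,0),1)$ in $R^\pm$, the rates become nonnegative and the solution stays in $[0,1]$. By uniqueness, $0\leq n\leq1$ also holds for (\ref{eq:B2}). Putting all derivatives on one factor of the convolution, we get $\|\partial^j_\e R^\pm\|_\infty\leq C(1+\|n\|_{C^j_b})$ for $j\leq2$. Gronwall's lemma then bounds first $\partial_\e n$ and next $\partial_\e^2n$ on finite time intervals. The solution is therefore global.

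To study the long time behavior, we parametrize collisions by $\e_2=\e+v$, $\e_3=\e'$, $\e_1=\e'+v$. Let
\[
\rd\mu_v(\e)=\rho(\e)\rho(\e+v)\rd\e,\qquad x(\e)=n^+(\e)n^-(\e+v),\qquad y(\e)=n^-(\e)n^+(\e+v).
\]
The bracket in (\ref{eq:B}) equals $X-Y$, with $X=x(\e)y(\e')$ and $Y=y(\e)x(\e')$. With the finite measure $\rd m=\rd\mu_v(\e)\rd\mu_v(\e')\rd v$, the usual symmetrization gives
\[
\frac{\rd}{\rd\tau}\int n\ph\rho\,\rd\e=\frac\pi2\int\big(\ph(\e)+\ph(\e_1)-\ph(\e_2)-\ph(\e_3)\big)(X-Y)\,\rd m .
\]
So density and energy are conserved. Define
\[
\cS(n)=-\int(n^+\log n^++n^-\log n^-)\rho\,\rd\e,\qquad\cD(n)=\frac\pi2\int(X-Y)^2\,\rd m .
\]
If $n_0$ is bounded away from $0$ and $1$, then so is $n$ on finite time intervals. Taking $\ph=\log(n^+/n^-)$ and using $(X-Y)\log(X/Y)\geq(X-Y)^2$, we find
\[
\cS(n(\tau'))-\cS(n(\tau))\geq\int_\tau^{\tau'}\cD(n(s))\,\rd s\qquad(\tau\leq\tau').
\]
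The flow is continuous in $C_b$, so this inequality extends to all $n_0$.

Assume now that $n_0\not\equiv0,1$. Then $0<\cS(n_0)\leq\cS(n(\tau))\leq\log2$. Hence $\int\min(n^+,n^-)\rho\,\rd\e\geq c>0$ for all $\tau$, and there are $\tau_j\to\infty$ with $\cD(n(\tau_j))\to0$. Let $z=x+y$ and $\Delta=y-x$. Then $\Delta(\e)=n(\e)-n(\e+v)$ and $\min(n^+,n^-)\leq z\leq1$, so $\int z\,\rd\mu_v\geq c'>0$ for $|v|\leq1$. Integrating the identity $z(\e)\Delta(\e')-\Delta(\e)z(\e')=2(X-Y)$ over $\e'$, we get
\begin{equation}\label{eq:wedge}
\Delta(\e)\int z\,\rd\mu_v=z(\e)\int\Delta\,\rd\mu_v-2\int(X-Y)\,\rd\mu_v(\e').
\end{equation}
The quantity
\[
\int\Delta\,\rd\mu_v=\int n(\e)\rho(\e)\big(\rho(\e+v)-\rho(\e-v)\big)\rd\e
\]
is smooth in $v$ and bounded by $C|v|$. Thus, for $0<\ell\leq1$,
\[
\frac1{2\ell}\int_{-\ell}^\ell\rd v\int|n(\e+v)-n(\e)|\,\rd\mu_v(\e)\leq C\ell+C\ell^{-1}\cD(n)^{1/2}.
\]
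The averages of $n(\tau_j)$ over intervals of length $2\ell$ are uniformly Lipschitz, and by this estimate they approximate $n(\tau_j)$ in $L^1_{\rm loc}$ up to $O(\ell)+o(1)$. So a subsequence of $n(\tau_j)$ converges almost everywhere. Its limit $n_\infty$ has the density and energy of $n_0$, and it satisfies $\cD(n_\infty)=0$ and $\cS(n_\infty)=\lim_{\tau\to\infty}\cS(n(\tau))>0$.

For $n_\infty$, the last term in (\ref{eq:wedge}) vanishes for almost every $(v,\e)$. We divide by $v$ and let $v\to0$. Since $z\to2n_\infty(1-n_\infty)$ in $L^1_{\rm loc}$, we obtain $n_\infty'=-\beta n_\infty(1-n_\infty)$ in the sense of distributions, for some $\beta\in\bR$. Hence $n_\infty$ is a Fermi--Dirac distribution. Finally, every $n$ with the density and energy of $n_\infty$ satisfies
\[
\cS(n_\infty)-\cS(n)=\int\sum_\pm n^\pm\log\frac{n^\pm}{n_\infty^\pm}\,\rho\,\rd\e\geq2\int(n-n_\infty)^2\rho\,\rd\e .
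\]
This proves both the convergence and the uniqueness of $n_\infty$.
\end{proof}

\section{Derivation of the Boltzmann Equation}\label{sec:proof}

We now compare the solution of (\ref{eq:KB}) with that of (\ref{eq:B}). Corollary \ref{cor} is a direct consequence of Theorem \ref{thm:main} and Proposition \ref{prop:B}, so only the theorem remains to be proved.

\begin{proof}[Proof of Theorem \ref{thm:main}]
For the solution $n$ of (\ref{eq:B}), define
\[
F^\pm_\tau(u)=\int n^\pm(\tau,\e)e^{-i\e u}\rho(\e)\,\rd\e,\qquad r^\pm_\tau(u)=F^\pm_\tau(u)^2\,\overline{F^\mp_\tau(u)} .
\]
By Proposition \ref{prop:B} and two integrations by parts, there is $K_0\geq1$ such that
\begin{equation}\label{eq:F}
|F^+_\tau(u)|+|F^-_\tau(u)|\leq K_0\,\vt(u)\qquad\text{for }0\leq\tau\leq\tau_0 .
\end{equation}
Since $r^\pm_\tau(-u)=\overline{r^\pm_\tau(u)}$, Fourier inversion gives
\begin{equation}\label{eq:Rr}
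R^\pm(\tau,\e)=2\,{\rm Re}\int_0^\infty r^\pm_\tau(u)e^{i\e u}\,\rd u .
\end{equation}
We set
\[
M=2K_0\,e^{64(K_0+2)\tau_0}+2 .
\]
For given $U$, consider any subsequence as in Section \ref{sec:limit}, and let
\[
\eta(t)={\rm ess\,sup}_\e\,|n_\e(t)-n(U^2t,\e)| .
\]
Below, $C$ and $U_0$ depend only on $n_0$ and $\tau_0$. We will show that for $0<|U|\leq U_0$ and $t_*\leq\tau_0/U^2$,
\begin{equation}\label{eq:boot}
\|\cG\|_*\leq M\qquad\Longrightarrow\qquad\sup_{t\leq t_*}\eta(t)\leq C|U|\quad\text{and}\quad\|\cG\|_*\leq M/2 .
\end{equation}
The norm $\|\cG\|_*$ is continuous in $t_*$ and equals one at $t_*=0$. So (\ref{eq:boot}) implies that both conclusions hold for $t_*=\tau_0/U^2$. By Proposition \ref{prop:KB}(iii), and because every subsequence has a further subsequence of the kind considered, this proves (\ref{eq:main}).

We assume $\|\cG\|_*\leq M$, so that Proposition \ref{prop:weak} applies. All times below lie in $[0,t_*]$.

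\medskip

{\it Step 1: the bound on $\eta$.} Since $\|\Sigma\|_*\leq CU^2$ and $|G^\pm_\e|\leq1$, the right side of (\ref{eq:KB}) is at most $CU^2$. Thus $e^{i\e(t-s)}G^\pm_\e(t,s)$ is Lipschitz in both variables, with constant $CU^2$. Comparing with the value at $s=t$, we find
\begin{equation}\label{eq:markov}
\big|G^\pm_\e(t,s)-e^{-i\e(t-s)}n^\pm(U^2t,\e)\big|\leq\eta(t)+CU^2|t-s| .
\end{equation}
We integrate against $\rho$ and use $\|G-\cG\|_*\leq CU^2$. With $u=t-s$, this gives
\begin{equation}\label{eq:GF}
\big|\cG^\pm(t,s)-F^\pm_{U^2t}(u)\big|\leq\eta(t)+CU^2(1+|u|).
\end{equation}
Both $\cG^\pm$ and $F^\pm$ are bounded by $C\vt(u)$. Hence Proposition \ref{prop:weak} yields
\begin{equation}\label{eq:Sr}
\big|\Sigma^\pm(t,s)-U^2r^\pm_{U^2t}(u)\big|\leq CU^2\big(\eta(t)+U^2(1+|u|)\big)\vt(u)^2+C|U|^3\vt(u).
\end{equation}
From (\ref{eq:KB}), (\ref{eq:prod}) and the symmetry of $G_\e$, we obtain the exact equation
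\[
\partial_tn_\e(t)=2\,{\rm Re}\int_0^t\Big(\Sigma^-(t,s)G^+_\e(s,t)-\Sigma^+(t,s)G^-_\e(s,t)\Big)\rd s .
\]
We first replace $\Sigma^\pm(t,s)$ by $U^2r^\pm_{U^2t}(u)$, using (\ref{eq:Sr}). We then replace $G^\pm_\e(s,t)$ by $e^{i\e u}n^\pm(U^2t,\e)$, using the complex conjugate of (\ref{eq:markov}) and the bound $|r^\pm|\leq C\vt^3$. Finally we extend the integration over $u$ from $[0,t]$ to $[0,\infty)$. By (\ref{eq:Rr}) and (\ref{eq:B2}), the resulting expression is $U^2(\partial_\tau n)(U^2t,\e)$. Collecting the errors,
\[
\big|\partial_t\big(n_\e(t)-n(U^2t,\e)\big)\big|\leq CU^2\big(\eta(t)+|U|+\vt(t)\big).
\]
Since $\eta(0)=0$ and $U^2t_*\leq\tau_0$, Gronwall's lemma gives $\eta(t)\leq C|U|$.

\medskip

{\it Step 2: a bound on $\Sigma$ that does not involve $M$.} Let $f=|\cG^+(t,s)|+|\cG^-(t,s)|\leq1$ and $u=t-s$. Then $|\Sigma^+_2(t,s)|+|\Sigma^-_2(t,s)|\leq U^2f^3$. If $1+|u|\geq M$, we have
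\[
f^3/\vt(u)\leq M^3\vt(u)^2\leq1 .
\]
If $1+|u|\leq M$, then (\ref{eq:F}), (\ref{eq:GF}) and Step 1 give
\[
f^3/\vt(u)\leq f/\vt(u)\leq K_0+C|U| .
\]
For $U_0$ small enough, we conclude from Proposition \ref{prop:weak} that
\begin{equation}\label{eq:Sig}
\|\Sigma\|_*\leq(K_0+2)U^2 .
\end{equation}

\medskip

{\it Step 3: decay of $\cG$.} Define
\[
\Gamma^\pm(t,t';\lambda)=\int e^{i\e(t-t')}G^\pm_\e(t,t')\,e^{-i\e\lambda}\rho(\e)\,\rd\e,
\]
\[
\Phi(s;\lambda)=\sup_{t,t'\leq s}\sum_\pm|\Gamma^\pm(t,t';\lambda)| .
\]
Then $\Gamma^\pm(0,0;\lambda)=F_0^\pm(\lambda)$ and $\Gamma^\pm(t',t;-\lambda)=\overline{\Gamma^\pm(t,t';\lambda)}$. In particular $\Phi(s;\cdot)$ is even. In terms of $\Gamma$, equation (\ref{eq:KB}) becomes
\[
i\partial_t\Gamma^\pm(t,t';\lambda)=\int\Big(\Sigma^R(t,s)\Gamma^\pm(s,t';\lambda-t+s)+\Sigma^\pm(t,s)\Gamma^A(s,t';\lambda-t+s)\Big)\rd s .
\]
Therefore $\sum_\pm|\partial_t\Gamma^\pm(t,t';\cdot)|\leq2\|\Sigma\|_*\,\vt*\Phi(\max(t,t');\cdot)$, and by symmetry the same bound holds for $\partial_{t'}$. We integrate from $(0,0)$ to $(t,t')$ along the path $s\mapsto(\min(s,t),\min(s,t'))$. Using (\ref{eq:F}), we get
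\[
\Phi(t;\cdot)\leq K_0\vt+4\|\Sigma\|_*\int_0^t\vt*\Phi(s;\cdot)\,\rd s .
\]
We iterate this inequality. The remainder tends to zero because $\Phi\leq2$. With $\vt*\vt\leq16\vt$ and (\ref{eq:Sig}), we obtain
\begin{equation}\label{eq:Phi}
\Phi(t_*;\lambda)\leq K_0\,e^{64\|\Sigma\|_*t_*}\,\vt(\lambda)\leq(M/2-1)\,\vt(\lambda).
\end{equation}
Since $G^\pm(t,t')=\Gamma^\pm(t,t';t-t')$, it follows that $\|G\|_*\leq M/2-1$. Thus $\|\cG\|_*\leq M/2-1+CU^2\leq M/2$ for $U_0$ small. This completes the proof of (\ref{eq:boot}), and hence of (\ref{eq:main}).

\medskip

{\it Step 4: Wick's rule.} Take $t_*=\tau_0/U^2$. By (\ref{eq:Phi}),
\[
|\widehat G^\pm_\lambda(t,t')|=|\Gamma^\pm(t,t';t-t'-\lambda)|\leq C\vt(t-t'-\lambda).
\]
By Lemma \ref{lem:imp}, $P_\lambda=\sum_{j\geq0}(-\cG T)^j\widehat G_\lambda$. Since $\|\cG T\|_*\leq CU^2$, the kernel $P_\lambda$ obeys a bound of the same form. The second formula in (\ref{eq:lang}) then gives
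\[
\|c^\lambda_\sigma(t)-a^\lambda_\sigma(t)\|\leq C|U|\qquad\text{for all }\lambda\in\bR,\ t\leq t_* .
\]
The fields $a^\lambda_\sigma(t)$ of the impurity model satisfy Wick's rule exactly, and all fields have norm one. Hence the $c^\lambda_\sigma(t)$ satisfy it up to an error $C_m|U|$. Their moments are the limits of the moments on the lattice, and (\ref{eq:mainwick}) follows.
\end{proof}

\end{document}
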